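\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\title{Reconstructing the Hecke category from its Grothendieck ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\k}{\Bbbk}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\hM}{\widehat{\mathbb{M}}}
\newcommand{\uw}{\underline{w}}
\newcommand{\ux}{\underline{x}}
\newcommand{\uy}{\underline{y}}
\newcommand{\uz}{\underline{z}}
\newcommand{\ue}{\mathbf{e}}
\newcommand{\uc}{\mathbf{c}}
\newcommand{\oR}{\overline{R}}
\newcommand{\oB}{\overline{B}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
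\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\gdim}{gdim}
\DeclareMathOperator{\LL}{LL}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\begin{abstract}
We show that the Hecke category can be recovered from its Grothendieck ring.
For a finite irreducible Coxeter group, every categorification of a basis of Kazhdan--Lusztig type has the category of Soergel bimodules over the coinvariant algebra as a quotient.
This holds in characteristic zero and, for Weyl groups, in very good characteristic.
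Hence the $p$-canonical basis is the only such basis that can be categorified in characteristic $p$.
For every prime $p$, the Kazhdan--Lusztig basis of a large symmetric group has no categorification in characteristic $p$.
For an arbitrary Coxeter system, we prove that a categorification obeying Soergel's Hom formula is the Hecke category of a realization.
\end{abstract}

\maketitle

\section{Introduction}

Fix a Coxeter system $(W,S)$ with Hecke algebra $H$.
Several monoidal categories are known to have $H$ as their Grothendieck ring: Soergel bimodules \cite{So07}, parity sheaves on flag varieties \cite{JMW}, the diagrammatic category of Elias and Williamson \cite{EW}, and Abe's bimodules \cite{Abe19}.
The diagrammatic category is given by generators and relations. Its last missing relation, in type $H_3$, was recently computed by Sandvik \cite{San} and Nechitailo \cite{Nec}.

All of these constructions start from a reflection representation of $W$, and they agree under mild hypotheses.
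For the geometric representation in characteristic zero, the indecomposable objects give the Kazhdan--Lusztig basis $\{b_w\}$ \cite{EW14}.
In characteristic $p$ they give the $p$-canonical basis \cite{JW}.
For the symmetric group $S_n$ the two bases differ at primes that are exponentially large in $n$, which is the source of Williamson's counterexamples to the expected bound in Lusztig's conjecture \cite{Wil}.

One can ask whether this behavior belongs to the Hecke algebra or only to these constructions.
Is there another categorification of $H$, perhaps with no polynomial ring in it at all?
Could it realize the Kazhdan--Lusztig basis in characteristic $p$?
The purpose of this paper is to answer these questions.

By a \emph{categorification} we mean a graded Krull--Schmidt monoidal category with Grothendieck ring $H$, generated by self-dual objects $B_s$ that lift the $b_s$ (Definition~\ref{def:cat}).
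A basis $\{c_w\}$ of $H$ is \emph{of Kazhdan--Lusztig type} if
\[ c_w \in b_w + \sum_{x<w} \Z[v^{\pm 1}]\, b_x \]
for all $w$, and $c_w=b_w$ when $w$ is the longest element or lies in a standard parabolic subgroup of rank at most $2$.

\begin{theorem}[Theorem \ref{thm:finite}]\label{thm:intro1}
Let $W$ be finite and irreducible, and let $\k$ be algebraically closed of characteristic $p\geq 0$.
Assume that $p=0$, or that $W$ is a Weyl group and $p$ is very good.
Let $\cC$ be a categorification over $\k$ of a basis of Kazhdan--Lusztig type.
Then this basis is the $p$-canonical basis.
Moreover, after possibly reversing the grading, there is a full monoidal functor from $\cC$ to Soergel bimodules over the coinvariant algebra which is bijective on indecomposable objects.
\end{theorem}

Beyond the self-duality of the $B_s$, the only assumption on morphisms is that each graded piece is finite-dimensional.
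We assume no Hom formula, no positivity of the grading, and no action of a polynomial ring.
The theorem therefore characterizes the $p$-canonical basis in terms of $H$ and $p$ alone.

\begin{corollary}[Corollary \ref{cor:nogo}]
For every prime $p$ and all large $n$, the Kazhdan--Lusztig basis of $S_n$ has no categorification over an algebraically closed field of characteristic $p$.
There is also a constant $c>1$ such that, for each large $n$, the same holds for some prime $p>c^n$.
\end{corollary}

The functor in Theorem~\ref{thm:intro1} can have a kernel, as the ordinary category of Soergel bimodules shows.
If the sizes of the morphism spaces are prescribed, then we obtain an equivalence, and we can treat every Coxeter system.

\begin{theorem}[Theorem \ref{thm:general}]\label{thm:intro2}
Let $(W,S)$ be arbitrary and let $\k$ be a field of characteristic different from $2$.
Every categorification of $H$ over $\k$ that satisfies Soergel's Hom formula is monoidally equivalent to the Hecke category of a realization.
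The realization is unique up to rescaling the roots.
\end{theorem}

In particular, the Elias--Williamson relations, including the $H_3$ relation, are forced by the Grothendieck ring and the Hom formula whenever the realization is balanced.

There are two main difficulties in proving Theorem~\ref{thm:intro1}.
\begin{enumerate}
\item The category $\cC$ comes with no polynomials, and it may have morphisms of arbitrarily negative degree.
\item The ring $H$ is symmetric under $v\leftrightarrow v^{-1}$, so each generator $B_s$ could in principle point in its own direction.
\end{enumerate}
We address the first by letting $\cC$ act on the object attached to the longest element. This produces a local algebra $A$ of dimension $|W|$.
For the second, a count of homomorphisms between small $A$-modules shows that adjacent generators point in the same direction.
It follows that $A$ is positively graded. The one-color relations then hold automatically, and they identify $A$ with the coinvariant algebra.

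\begin{remark}
The model for these results is the theorem of Kazhdan and Wenzl \cite{KW}, which reconstructs semisimple tensor categories of type $A$ from their fusion rules.
A related theorem for categorified quantum groups is due to Cautis and Lauda \cite{CL}.
Probing a category with the object attached to the longest element is Soergel's idea \cite{So90}.
The action in \S\ref{ss:action} is a cell $2$-representation in the sense of Mazorchuk and Miemietz \cite{MM}, and the first half of Lemma~\ref{lem:free} adapts their construction of Duflo involutions.
Section~\ref{sec:general} uses Libedinsky's light leaves \cite{Lib} and the triangularity of their localization matrices \cite{EW, San}.
\end{remark}

\subsection{Statement on AI Usage}
This paper was written by an AI model. No proof relies on a computer calculation.

\section{Hecke Algebras and Soergel Bimodules}

\subsection{Coxeter systems}

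We assume that $S$ is finite. A subset $J\subset S$ is \emph{finitary} if $W_J$ is finite, and then $w_J$ is its longest element.
We abbreviate ``reduced expression'' to \emph{rex}.

The $\Z[v^{\pm1}]$-algebra $H$ has standard basis $\{h_w\}$ and Kazhdan--Lusztig basis $\{b_w\}$, with $b_s=h_s+v$ and $b_s^2=(v+v^{-1})b_s$.
For an expression $\uw=(s_1,\ldots,s_k)$, put $b_{\uw}=b_{s_1}\cdots b_{s_k}$.
Let $x\mapsto x^*$ be the anti-automorphism that inverts $v$ and fixes each $b_s$, so that $b_w^*=b_{w^{-1}}$.
Let $\tau(x)$ be the coefficient of $h_1$ in $x$. Deodhar's formula reads
\begin{equation}\label{eq:deodhar}
\tau(b_{\uw})=\sum_{\uw^{\ue}=1} v^{d(\ue)},
\end{equation}
where $\ue$ runs over subexpressions and $d(\ue)$ is the defect.
Let $\chi$ be the character with $\chi(b_s)=v+v^{-1}$. If $W$ is finite with longest element $w_0$, then
\begin{equation}\label{eq:absorb}
x\,b_{w_0}=b_{w_0}x=\chi(x)b_{w_0} \quad (x \in H), \qquad \chi(b_{w_0})=v^{-\ell(w_0)}\sum_{w} v^{2\ell(w)}.
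\end{equation}

Now let $I=\{s,t\}$ with $m=m_{st}<\infty$. For $x,y\in W_I$ we have
\begin{equation}\label{eq:dihedral}
\tau(b_x)=v^{\ell(x)}, \qquad \tau(b_y^*b_x)\in\delta_{xy}+v\Z[v].
\end{equation}
Suppose that $u\in I$ and $ux>x$. If $\ell(x)=1$, then $b_ub_x=b_{ux}$.
If $2\leq \ell(x)<m$, then $b_ub_x=b_{ux}+b_y$, where $y$ is obtained from $x$ by deleting its first letter.
We write ${}_s\underline{m}$ for the alternating expression of length $m$ that starts with $s$.

\subsection{Categorifications}

A \emph{graded monoidal category} is an additive $\k$-linear monoidal category with a shift $X\mapsto X(1)$ that is compatible with the tensor product.
Thus elements of the spaces $\Hom^n(X,Y)=\Hom(X,Y(n))$ can be composed and tensored, with no signs in the interchange law.
We always assume that idempotents split and that each $\Hom^n(X,Y)$ is finite-dimensional, so that the Krull--Schmidt theorem holds.
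We write $XY$ for $X\otimes Y$, $\one$ for the unit, and $\Hom^\bullet=\bigoplus_n\Hom^n$.
The split Grothendieck ring $[\cC]$ is a $\Z[v^{\pm1}]$-algebra with $v[X]=[X(1)]$.

\begin{definition}\label{def:cat}
A \emph{categorification} of $H$ is a graded monoidal category $\cC$ together with an isomorphism of $\Z[v^{\pm1}]$-algebras $\ch:[\cC]\to H$ and objects $B_s$ with $\ch B_s=b_s$, such that:
\begin{enumerate}
\item each $B_s$ is self-dual, meaning that there are degree $0$ maps $\one\to B_sB_s$ and $B_sB_s\to\one$ satisfying the two zigzag identities;
\item each indecomposable object is a shifted summand of some $B_{\uw}=B_{s_1}\cdots B_{s_k}$.
\end{enumerate}
It \emph{categorifies a basis} $\{c_w\}$ if its indecomposable objects are the shifts of objects $C_w$ with $\ch C_w=c_w$.
It \emph{satisfies the Hom formula} if $R=\End^\bullet(\one)$ is the symmetric algebra on $\End^2(\one)$ and each $\Hom^\bullet(B_{\uw},\one)$ is a free $R$-module of graded rank $\tau(b_{\uw})$.
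\end{definition}

Two objects with the same character are isomorphic, and no nonzero object is isomorphic to a proper shift of itself.
Every object $X$ has duals, and these have character $(\ch X)^*$.
\emph{Reversing the grading} means replacing $(1)$ by $(-1)$ and composing $\ch$ with the bar involution. This gives another categorification.

\subsection{Realizations}

A \emph{realization} $\fh$ consists of a finite-dimensional vector space $\fh^*$, nonzero vectors $\alpha_s\in\fh^*$, and nonzero functionals $\partial_s$ on $\fh^*$ with $\partial_s(\alpha_s)=2$, such that $s(f)=f-\partial_s(f)\alpha_s$ defines an action of $W$.
Its Cartan matrix is $a_{st}=\partial_s(\alpha_t)$.
\emph{Rescaling} replaces $(\alpha_s,\partial_s)$ by $(c_s\alpha_s,c_s^{-1}\partial_s)$.
We do not require $\fh$ to be balanced.

Put $R=\Sym(\fh^*)$ with $\fh^*$ in degree $2$, and put $Q=\Frac(R)$. Extend $\partial_s$ to the Demazure operator on $R$, and choose $\delta_s\in\fh^*$ with $\partial_s(\delta_s)=1$.
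Let $B_s^{\fh}=R\otimes_{R^s}R(1)$, with products $B^{\fh}_{\uw}$.
After localization, $B_{\uw}^{\fh}$ is a sum of twisted bimodules $Q_{\uw^{\ue}}$, one for each subexpression $\ue$.
Abe's morphisms are the bimodule maps that preserve the resulting decomposition indexed by $W$; see \cite[\S2]{San}.
Among them are the one-color morphisms
\[
\epsilon(f\otimes g)=fg,\quad \eta(1)=\delta_s\otimes1-1\otimes s(\delta_s),\quad \mu(f\otimes g\otimes h)=\partial_s(g)f\otimes h,\quad \nu(f\otimes g)=f\otimes1\otimes g.
\]
Call $\fh$ \emph{admissible} if, whenever $m_{st}<\infty$, there is a degree $0$ morphism $\beta_{st}:B^{\fh}_{{}_s\underline{m}}\to B^{\fh}_{{}_t\underline{m}}$ that preserves the $1$-tensor $1\otimes\cdots\otimes1$.
The \emph{Hecke category} $\sH(\fh)$ consists of the summands of sums of shifts of the $B^{\fh}_{\uw}$.

\begin{theorem}[{\cite{Abe19}}]\label{thm:abe}
If $\fh$ is admissible, then $\sH(\fh)$ is a categorification of $H$ that satisfies the Hom formula.
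The morphisms between the $B^{\fh}_{\uw}$ are generated by polynomials, the one-color morphisms, and the $\beta_{st}$.
\end{theorem}

\subsection{Soergel modules}

Theorem~\ref{thm:intro1} will be proved in the following setting.

\begin{assumption}\label{ass:finite}
The group $W$ is finite and irreducible, and $\k$ is algebraically closed of characteristic $p\ge0$. Either $p=0$, or $W$ is a Weyl group and $p$ is very good.
The latter means $p\nmid n$ for $S_n$, $p\neq2$ in types $B,C,D$, $p\neq2,3$ in types $E_6,E_7,F_4,G_2$, and $p\neq2,3,5$ in type $E_8$.
\end{assumption}

A \emph{standard Cartan matrix} is the usual integral Cartan matrix if $W$ is a Weyl group.
Otherwise it is the image of $(-2\cos(\pi/m_{st}))$ under an embedding into $\k$ of the number field generated by its entries.
Under Assumption~\ref{ass:finite}, such a matrix is invertible.
The corresponding \emph{standard realization} has the $\alpha_s$ as a basis of $\fh^*$, and it is admissible \cite{Abe21}.

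For a standard realization, the characters of the indecomposable objects of $\sH(\fh)$ form the $p$-canonical basis $\{{}^pb_w\}$.
This basis is bar-invariant and of Kazhdan--Lusztig type \cite{JW}, and it equals $\{b_w\}$ when $p=0$ \cite{EW14}.
Let $\oR=R/R^W_+R$ be the coinvariant algebra.

\begin{theorem}\label{thm:struktur}
Let $\fh$ be a standard realization.
\begin{enumerate}
\item We have $\dim\oR=|W|$. If $\uw$ is a rex of $w_0$, then the $1$-tensor generates a copy of $\oR$ in the left $R$-module $B^{\fh}_{\uw}\otimes_R\k$.
\item For $B,B'\in\sH(\fh)$, the map $\Hom^\bullet(B,B')\otimes_R\k\to\Hom^\bullet_R(B\otimes_R\k,B'\otimes_R\k)$ is an isomorphism.
\end{enumerate}
\end{theorem}

This is due to Soergel for Weyl groups when $p$ is zero or exceeds the Coxeter number \cite{So90,So00}.
For very good $p$, see \cite[\S4]{AR} together with the description of $\sH(\fh)$ by parity sheaves in \cite[Part III]{RW}.
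For the non-crystallographic groups, see \cite[\S1.7]{Ric}.

Put $\oB=B\otimes_R\oR$. This is an $\oR$-bimodule because $R^W$ acts centrally on $B$.
Let $\overline{\sH}(\fh)$ be the full monoidal subcategory of graded $\oR$-bimodules formed by the $\oB$.

\begin{corollary}\label{cor:twosided}
The functor $\sH(\fh)\to\overline{\sH}(\fh)$ is full and bijective on indecomposable objects.
\end{corollary}
\begin{proof}
Let $\varphi:B\to B'\otimes_R\oR^{\geq n}$ be a bimodule map.
Its image modulo $\oR^{>n}$ is a map from $B$ to a sum of shifts of $B'\otimes_R\k$.
By Theorem~\ref{thm:struktur}, we can subtract from $\varphi$ a sum of terms $\psi\cdot f$, with $\psi\in\Hom^\bullet(B,B')$ and $f\in\oR^n$, so that the result lands in $B'\otimes_R\oR^{>n}$.
Fullness follows by induction.
A full functor between Krull--Schmidt categories that kills no nonzero object preserves indecomposable objects and reflects isomorphisms.
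\end{proof}

\subsection{Coherence}

For infinite groups we will use the following form of the main theorem of \cite{EW17}.

\begin{theorem}[{\cite{EW17}}]\label{thm:coherence}
Consider the strict monoidal groupoid generated by objects $s\in S$ and isomorphisms $(s,s)\to\varnothing$ and ${}_s\underline{m}\to{}_t\underline{m}$.
Impose the relation $\varphi=\psi$ whenever $\varphi$ and $\psi$ have the same source and target and involve only the letters of one finitary subset.
Then any two morphisms with the same source and target are equal.
\end{theorem}

\section{The One-Color Relations}

In this section we show that the one-color relations follow from a bound on degrees.
For $f\in\End^\bullet(\one)$ and an object $B$, write $f^L=f\otimes\id_B$ and $f^R=\id_B\otimes f$.

\begin{proposition}\label{prop:onecolor}
Let $B$ be a self-dual object of a graded monoidal category, with $BB\cong B(1)\oplus B(-1)$.
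Assume that $\End^0(B)=\k$ and $\End^n(B)=0$ for $n<0$.
\begin{enumerate}
\item The spaces $\Hom^1(B,\one)$, $\Hom^1(\one,B)$, $\Hom^{-1}(BB,B)$ and $\Hom^{-1}(B,BB)$ are lines. They have generators $\epsilon,\eta,\mu,\nu$ that make $B$ a Frobenius algebra with $\mu\nu=0$.
\item Put $\alpha=\epsilon\eta$. For $f\in\End^2(\one)$, define $\partial(f)\in\k$ by $\mu(\id\otimes f\otimes\id)\nu=\partial(f)\id$, and put $s(f)=f-\partial(f)\alpha$. Then $\partial(\alpha)=2$ and
\begin{equation}\label{eq:forcing}
f^L-s(f)^R=\partial(f)\,\eta\epsilon.
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
By duality,
\[\End^n(B)\cong\Hom^n(\one,BB)\cong\Hom^{n+1}(\one,B)\oplus\Hom^{n-1}(\one,B).\]
Thus $\Hom^n(\one,B)$ vanishes for $n\leq0$ and is a line for $n=1$. The same holds for $\Hom^n(B,\one)$.
Let $\mu$ be the projection of $BB$ onto $B(-1)$, and let $\nu$ be the inclusion of $B(1)$.
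They span their morphism spaces, $\mu\nu=0$ by degree, and $\nu\mu$ spans $\End^{-2}(BB)$.
The cup and cap must therefore have the form $\nu\eta$ and $\epsilon\mu$.

Write $(\mu\otimes\id)(\id\otimes\nu)=\lambda\nu\mu$. The first zigzag identity says that
\[\lambda\cdot(\epsilon\otimes\id)\nu\cdot\mu(\id\otimes\eta)=\id,\]
so the last two factors are nonzero scalars.
The second zigzag identity shows the same for $(\id\otimes\epsilon)\nu$ and $\mu(\eta\otimes\id)$.
Precomposing with $\eta$ shows that $\mu(\eta\otimes\id)=\mu(\id\otimes\eta)$, and similarly for $\nu$.
We rescale $\mu$ and $\nu$ so that $\eta$ is a unit and $\epsilon$ is a counit.
The associativity, coassociativity and Frobenius relations each compare two elements of a line. Inserting units or counits shows that the two elements agree. This proves (1).

The map $(\eta\otimes\id,\ \nu):B(-1)\oplus B(1)\to BB$ has left inverse $(\mu,\ \epsilon\otimes\id-\alpha^L\mu)$.
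It is an isomorphism by the Krull--Schmidt theorem, so
\begin{equation}\label{eq:decomp}
\id_{BB}=(\eta\otimes\id)\mu+\nu(\epsilon\otimes\id)-\nu\alpha^L\mu.
\end{equation}
Precompose \eqref{eq:decomp} with $\id\otimes\eta$ to get $\id\otimes\eta=\eta\otimes\id+\nu\eta\epsilon-\nu\alpha^L$.
Adding the mirror image of this identity and cancelling $\nu$ gives $\alpha^L+\alpha^R=2\eta\epsilon$.
The map $x\mapsto\mu(x\otimes\id)\nu$ sends $\alpha^L$, $\alpha^R$ and $\eta\epsilon$ to $0$, $\partial(\alpha)$ and $1$, respectively. Hence $\partial(\alpha)=2$.

Finally, precompose \eqref{eq:decomp} with $(\id\otimes f\otimes\id)\nu$ and postcompose with $\id\otimes\epsilon$.
The result is $f^R=s(f)^L+\partial(f)\eta\epsilon$.
Replacing $f$ by $s(f)$ gives \eqref{eq:forcing}.
\end{proof}

Suppose that $\alpha\neq0$ and $\partial\neq0$.
By the twisted Leibniz rule, \eqref{eq:forcing} and the formula $\mu(\id\otimes f\otimes\id)\nu=\partial(f)$ then hold for all $f\in\Sym(\End^2(\one))$, with $\partial$ the Demazure operator.
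In particular, $s$-invariant polynomials slide across $B$.

\begin{lemma}\label{lem:absorption}
Suppose that $B_s$ satisfies the hypotheses of Proposition~\ref{prop:onecolor} in a categorification.
If $U$ is a summand of some $YB_s$, then $\id_U\otimes\epsilon$ is split surjective and $UB_s\cong U(1)\oplus U(-1)$.
The mirror statement also holds.
\end{lemma}
\begin{proof}
For $U=YB_s$, the map $\id_U\otimes\epsilon$ is split surjective and $\id_U\otimes\eta$ is split injective. Both properties pass to summands.
If $U$ is indecomposable, then $U(1)\not\cong U(-1)$, so $U(1)\oplus U(-1)$ is a summand of $UB_s$.
As $U$ runs over the summands of $YB_s$, these exhaust $YB_sB_s$.
\end{proof}

\section{Reconstruction for Finite Coxeter Groups}

Throughout this section Assumption~\ref{ass:finite} holds, and $\cC$ categorifies a basis $\{c_w\}$ of Kazhdan--Lusztig type. We put $T=C_{w_0}$.

\subsection{The action on the longest object}\label{ss:action}

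Let $E=\End^\bullet(T)$.
Since $T$ is indecomposable and not isomorphic to a proper shift of itself, the non-invertible homogeneous elements of $E$ span an ideal with quotient $\k$.
Up to shift, $\k$ is the only graded simple $E$-module.

For $B\in\cC$, let $\hM(B)=\Hom^\bullet(T,TB)$. This is an $E$-bimodule via $a\cdot f\cdot a'=(a\otimes\id)\circ f\circ a'$.
By \eqref{eq:absorb}, $TB$ is a sum of shifts of $T$ with graded multiplicity $\chi(\ch B)$.
Hence $\hM(B)$ is free of finite rank as a right module, and for all $Y$ and $B'$ there are isomorphisms
\begin{equation}\label{eq:tensor}
\hM(B)\otimes_E\Hom^\bullet(Y,T)\cong\Hom^\bullet(Y,TB),\qquad \hM(B)\otimes_E\hM(B')\cong\hM(BB').
\end{equation}
The first is composition, and the second is $f\otimes g\mapsto(f\otimes\id)\circ g$.

Put $\VV(B)=\hM(B)\otimes_E\k$. Let $\mathfrak a\subset E$ be the common annihilator of all the left modules $\VV(B)$, and put $A=E/\mathfrak a$.
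An element of $\mathfrak a$ kills $\hM(B)\otimes_E\VV(B')$ for every $B'$.
Expanding in a right basis of $\hM(B)$ gives $\mathfrak a\hM(B)\subset\hM(B)\mathfrak a$.
Thus $\MM(B)=\hM(B)\otimes_EA$ defines a monoidal functor
\[\MM:\cC\longrightarrow\{\text{graded $A$-bimodules}\}.\]
Each $\MM(B)$ is free as a right module, and $\VV(BB')=\MM(B)\otimes_A\VV(B')$.
If $\uw$ has length $r$, then $\MM(B_{\uw})\otimes_A-$ multiplies graded dimensions by $(v+v^{-1})^r$.
In particular, $\VV(B_{\uw})$ lives in degrees $-r,\ldots,r$, and its two extreme pieces are lines.

The module $\VV(T)$ has dimension $|W|$, so it contains a shift of $\k$.
By exactness, every $\VV(B)$ embeds, up to shift, in $\VV(BT)$, which is a sum of shifts of $\VV(T)$.
Therefore $A$ acts faithfully on $\VV(T)$. In particular, $A$ is finite-dimensional and local.

Write $\gdim U=\sum_n(\dim U^n)v^n$.
There is a $\Z[v^{\pm1}]$-linear map $\kappa:H\to\Z[v^{\pm1}]$ with
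\[\kappa(\ch B)=\gdim\Hom^\bullet_A(\VV(B),\k).\]
It records the head of $\VV(B)$: a simple quotient in degree $-j$ contributes $v^j$.
Since $B_s$ is self-dual, the functor $\MM(B_s)\otimes_A-$ is self-adjoint. Consequently
\begin{equation}\label{eq:homV}
\gdim\Hom_A^\bullet(\VV(B),\VV(B'))=\kappa\big((\ch B')^*\ch B\big).
\end{equation}
Indeed, this holds for $B'=B_{\uw}$ by adjunction, and the $b_{\uw}$ span $H$.

\begin{lemma}\label{lem:free}
The $A$-module $\VV(T)$ is free of rank one.
\end{lemma}
\begin{proof}
Let $N=\Hom^\bullet(\one,T)$. Since $b_{w_0}^*=b_{w_0}$, the object $T$ is isomorphic to its duals.
So \eqref{eq:tensor} gives isomorphisms of left $E$-modules
\[\hM(T)\otimes_EN\cong\Hom^\bullet(\one,TT)\cong E.\]
The functor $\hM(T)\otimes_E-$ is exact and faithful, and $E$ is cyclic. Hence $N$ is nonzero and finitely generated.
It therefore has a simple graded quotient, and it follows that $\VV(T)$ is a quotient of a shift of $E$.

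Thus $\VV(T)$ is cyclic, say $\VV(T)\cong A/\mathfrak b$ up to shift, and $\kappa(b_{w_0})$ is a power of $v$.
By \eqref{eq:absorb} and \eqref{eq:homV}, $\dim\End^\bullet_A(\VV(T))=|W|=\dim\VV(T)$.
Endomorphisms of $A/\mathfrak b$ correspond to the vectors killed by $\mathfrak b$, so $\mathfrak b$ kills all of $\VV(T)$.
Faithfulness gives $\mathfrak b=0$.
\end{proof}

\begin{lemma}\label{lem:range}
Let $\uw$ be a rex of $w$. Then $\VV(C_w)\neq0$, and $\VV(B_{\uw})$ has an indecomposable summand that is nonzero in both degrees $\pm\ell(w)$.
\end{lemma}
\begin{proof}
Let $\ux$ be a rex of $w_0w^{-1}$.
By triangularity of the basis, $T$ is a summand of both $B_{\ux}C_w$ and $B_{\ux}B_{\uw}$. This gives the first claim.
The module $\VV(T)$ is indecomposable, so it is a summand of $\MM(B_{\ux})\otimes_AU$ for some indecomposable summand $U$ of $\VV(B_{\uw})$.
Since $\VV(T)$ is nonzero in degrees $\pm\ell(w_0)$, the module $U$ is nonzero in degrees $\pm\ell(w)$.
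\end{proof}

\subsection{Positivity of the grading}

By Lemma~\ref{lem:range}, the two-dimensional module $\VV(B_s)$ is indecomposable.
So there is a sign $\sigma_s=\pm1$ such that its head lies in degree $-\sigma_s$ and its socle lies in degree $\sigma_s$. In other words, $\kappa(b_s)=v^{\sigma_s}$.

\begin{lemma}\label{lem:signs}
The sign $\sigma_s$ does not depend on $s$.
\end{lemma}
\begin{proof}
Since $W$ is irreducible, it suffices to rule out $m_{st}\geq3$ with $\sigma_s=1$ and $\sigma_t=-1$.
In this case no shift of $\VV(B_s)$ is isomorphic to $\VV(B_t)$.
The only maps between them send the head of one onto the socle of the other, and these have degree $0$.
By \eqref{eq:homV}, $\kappa(b_sb_t)=\kappa(b_tb_s)=1$.
Thus $U=\VV(B_sB_t)$ and $U'=\VV(B_tB_s)$ are both generated by a single vector of degree $0$. Both have graded dimension $v^{-2}+2+v^2$.

Evaluation on the generator embeds $\End^\bullet(U)$ in $U$. By \eqref{eq:homV}, we have coefficientwise
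\[(v+v^{-1})\,\kappa(b_tb_sb_t)\leq v^{-2}+2+v^2, \qquad\text{and so}\qquad \kappa(b_tb_sb_t)\leq v+v^{-1}.\]
Now $b_tb_sb_t=b_{tst}+b_t$ and $\kappa(b_t)=v^{-1}$. Also $\kappa(b_{tst})\neq0$, because $\VV(C_{tst})\neq0$.
Hence $\kappa(b_{tst})=v$. The same argument for $U'$ gives $\kappa(b_{sts})=v^{-1}$.
This is a contradiction if $m_{st}=3$.

If $m_{st}\geq4$, then $b_sb_tb_sb_t=b_{stst}+2b_sb_t$, so \eqref{eq:homV} gives $\dim\Hom^0(U,U')\geq2$.
The generator of $U$ can therefore be sent to any vector of degree $0$ in $U'$, and so $U\cong U'$. It follows that
\[\VV(B_sB_tB_s)\cong\VV(B_sB_sB_t)\cong U(1)\oplus U(-1).\]
No indecomposable summand of the right-hand side is nonzero in both degrees $\pm3$. This contradicts Lemma~\ref{lem:range}.
\end{proof}

Reversing the grading changes all of the signs and preserves our hypotheses. From now on we assume that $\sigma_s=1$ for all $s$.

Each $\VV(B_s)$ surjects onto $\k(1)$. By exactness, $\VV(B_{\uw})$ surjects onto $\k(r)$ when $\uw$ has length $r$.
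So its lowest line survives in its head.
If $\uw$ is a rex of $w$ and $c_w=b_w$, then this line lies in the summand $\VV(C_w)$, because $v^{-\ell(w)}$ occurs in $\chi(b_w)$. We conclude that
\begin{equation}\label{eq:lowest}
v^{\ell(w)}\text{ occurs in }\kappa(b_w)\text{ whenever }c_w=b_w.
\end{equation}

Let $\overline{\cC}$ be the quotient of $\cC$ by the kernel of $\MM$.
By Lemma~\ref{lem:range} no nonzero object is killed, so $\overline{\cC}$ is a categorification of the same basis.

\begin{proposition}\label{prop:positive}
We have $\gdim A=\sum_wv^{2\ell(w)}$.
Each $B_s$ satisfies the hypotheses of Proposition~\ref{prop:onecolor} in $\overline{\cC}$.
\end{proposition}
\begin{proof}
By \eqref{eq:lowest}, the generator of $\VV(T)$ has degree $-\ell(w_0)$. The first claim follows from Lemma~\ref{lem:free} and \eqref{eq:absorb}.
In particular, $A^0=\k$ and $A$ vanishes in negative degrees.
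The bimodule $\MM(B_s)$ therefore vanishes below degree $-1$, and its degree $-1$ piece is a line, spanned by a vector $g_s$.
Since $\VV(B_s)$ is generated in degree $-1$, Nakayama's lemma shows that $g_s$ generates $\MM(B_s)$ as a bimodule.
So every endomorphism of $\MM(B_s)$ of negative degree is zero, and every endomorphism of degree $0$ is a scalar.
\end{proof}

We now work in $\overline{\cC}$. Proposition~\ref{prop:onecolor} provides one-color morphisms, functionals $\partial_s$, and elements $\alpha_s\in\End^2(\one)$.
We regard $\End^2(\one)$ as a space of central elements in $A^2$, and we put $a_{st}=\partial_s(\alpha_t)$.

\subsection{The Cartan matrix}

Fix $I=\{s,t\}$ and put $m=m_{st}$.

\begin{lemma}\label{lem:dihedralhom}
For $x\in W_I$ we have $\kappa(b_x)=v^{\ell(x)}$.
Hence $\dim\Hom^0_A(\VV(C_x),\VV(C_y))=\delta_{xy}$ for $x,y\in W_I$.
\end{lemma}
\begin{proof}
By \eqref{eq:lowest}, it suffices to show that each $\VV(C_x)$ is cyclic. We use induction on length, the cases of length $0$ and $1$ being known.
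Suppose that $\VV(C_x)$ is cyclic, $x\neq1$, $u\in I$ and $ux>x$.
The head of $\VV(B_uC_x)$ has the same dimension as $\Hom^\bullet(\VV(C_x),\VV(B_u))$, and this is at most $2$.

If $\ell(x)\geq2$, then $\VV(B_uC_x)$ is the sum of $\VV(C_{ux})$ and another nonzero module, so both are cyclic.
If $\ell(x)=1$, then a head of dimension $2$ would force $\VV(C_x)\cong\VV(B_u)$.
We would then have $\VV(B_uC_x)\cong\VV(B_u)(1)\oplus\VV(B_u)(-1)$, contrary to Lemma~\ref{lem:range}.
This proves the first claim. The second follows from \eqref{eq:dihedral} and \eqref{eq:homV}.
\end{proof}

Let $[r]$ denote either of the two-colored quantum numbers attached to $(-a_{st},-a_{ts})$, as in \cite{Eli} or \cite[\S2.2]{San}.

\begin{proposition}\label{prop:cartan}
For both colorings, $[r]\neq0$ when $1\leq r<m$, and $[m]=0$.
Consequently $(a_{st})$ is a standard Cartan matrix after rescaling.
\end{proposition}
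\begin{proof}
Let $2\leq r\leq m$, and assume that $[j]\neq0$ for $1\le j<r$.
We recall the Jones--Wenzl recursion, which uses only the one-color relations \cite{Eli}.
The Jones--Wenzl projector of each alternating expression of length at most $r$ exists. Its image has character $b_x$, where $x$ is the corresponding element, so it is isomorphic to $C_x$.
Write $I=\{u,u'\}$, and let $x=u'y$ have length $r$, where $y$ has length $r-1$ and begins with $u$.
Let $i$ be the composite
\[C_y\longrightarrow B_uC_y\xrightarrow{\ \id\otimes\eta\otimes\id\ }B_uB_{u'}C_y\longrightarrow B_uC_x,\]
where the first map is induced by $\nu$ and the last is the projection.
Let $\pi:B_uC_x\to C_y$ be the analogous composite built from $\epsilon$ and $\mu$. The recursion states that
\[\pi i=-\frac{[r]}{[r-1]}\,\id,\]
with the coloring determined by $u$.

We claim that $\VV(i)$ and $\VV(\pi)$ are nonzero.
Since $\id_{B_s}\otimes\eta$ is split injective, we have $\VV(\eta)\neq0$.
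Hence $\MM(\eta)$ is split injective as a map of right modules, and $\VV(\eta\otimes\id_Y)$ is injective for every $Y$.
Similarly, $\VV(\epsilon\otimes\id_Y)$ is surjective.
Now $(\epsilon\otimes\id)i$ is the composite of $\eta\otimes\id:C_y\to B_{u'}C_y$ with the projection onto $C_x$.
It sends the highest line of $\VV(C_y)$ onto the highest line of $\VV(B_{u'}C_y)$, which lies in $\VV(C_x)$. So $\VV(i)\neq0$.
The same argument with lowest lines shows that $\VV(\pi(\eta\otimes\id))\neq0$.

If $r<m$, then $B_uC_x\cong C_{ux}\oplus C_y$.
By Lemma~\ref{lem:dihedralhom}, $\VV(i)$ and $\VV(\pi)$ are nonzero multiples of the inclusion and projection for $\VV(C_y)$. Hence $[r]\neq0$.
If $r=m$, then $C_y$ is not a summand of $B_uC_x\cong C_x(1)\oplus C_x(-1)$. Hence $[m]=0$.

It follows that $a_{st}=a_{ts}=0$ for $m=2$, and that $a_{st}a_{ts}=1,2,3$ for $m=3,4,6$, respectively.
For general $m$ and $p=0$, it follows that $a_{st}a_{ts}=q+2+q^{-1}$ for a primitive $m$-th root of unity $q$.
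The Coxeter graph is a tree, and it has at most one edge whose label is not $3$.
Rescaling allows us to replace the $a_{st}$ by any values with the same products $a_{st}a_{ts}$, so we can reach a standard Cartan matrix.
\end{proof}

\subsection{The reconstruction theorem}

\begin{theorem}\label{thm:finite}
Under Assumption~\ref{ass:finite}, let $\cC$ categorify a basis $\{c_w\}$ of Kazhdan--Lusztig type.
After possibly reversing the grading, there are a standard realization $\fh$ and a full monoidal functor $\cC\to\overline{\sH}(\fh)$ which sends $B_s$ to $\oB{}^{\fh}_s$ and is bijective on indecomposable objects.
Moreover, $c_w={}^pb_w$ for all $w$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:cartan}, the matrix $(a_{st})$ is invertible, so the $\alpha_s$ are linearly independent.
By Proposition~\ref{prop:positive}, $\dim A^2=|S|$.
Hence $A^2=\End^2(\one)$, and this space is $\fh^*$ for a standard realization $\fh$.
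We obtain a homomorphism from $R=\Sym(\fh^*)$ to the center of $A$.

By \eqref{eq:forcing}, $R^s$ acts in the same way on both sides of $\MM(B_s)$. So there is a map
\[R\otimes_{R^s}A(1)\longrightarrow\MM(B_s),\qquad f\otimes a\mapsto fg_sa.\]
It is surjective, because $g_s$ and $A^2g_s$ span $\VV(B_s)$.
Both sides are free right $A$-modules of rank two, so it is an isomorphism.
It follows that $\VV(B_{\uw})\cong B^{\fh}_{\uw}\otimes_R\k$ as left $R$-modules.

Let $\uw$ be a rex of $w_0$. The lowest line of $\VV(B_{\uw})$ generates a copy of $\oR$ under $R$, by Theorem~\ref{thm:struktur}.
It generates the free module $\VV(T)$ under $A$.
Both have dimension $|W|$, so $R\to A$ induces an isomorphism $\oR\cong A$.
Therefore $\MM(B_s)\cong\oB{}^{\fh}_s$, and $\MM(B_{\uw})\cong\oB{}^{\fh}_{\uw}$ for all $\uw$.

We show next that $\MM$ is full.
By Theorem~\ref{thm:abe} and Corollary~\ref{cor:twosided}, it suffices to find the generating morphisms in its image.
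The polynomials are generated by the $\alpha_s$.
By the Hom formula in $\sH(\fh)$ and Corollary~\ref{cor:twosided}, each of the other generators spans its morphism space in $\overline{\sH}(\fh)$. So it suffices to find a nonzero morphism of $\overline{\cC}$ in each of these spaces.
For the one-color generators, we use Proposition~\ref{prop:onecolor}.
For $\beta_{st}$, we use the composite $B_{{}_s\underline{m}}\to C_{w_I}\to B_{{}_t\underline{m}}$ of a projection and an inclusion.

Since $\MM$ is full and kills no nonzero object, it is bijective on indecomposable objects.
The two maps $[\cC]\to H$ given by $\ch$ and by the character of $\MM(-)$ agree on the $B_{\uw}$, so they are equal.
Thus the $c_w$ coincide with the ${}^pb_w$ up to order and powers of $v$, and triangularity gives $c_w={}^pb_w$.
This basis is bar-invariant, so the conclusion is unaffected if the grading was reversed.
\end{proof}

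\begin{corollary}\label{cor:nogo}
Let $\k$ be algebraically closed of characteristic $p>0$.
\begin{enumerate}
\item Under Assumption~\ref{ass:finite}, the Kazhdan--Lusztig basis has a categorification over $\k$ if and only if ${}^pb_w=b_w$ for all $w$.
\item For fixed $p$ and all large $n$, the Kazhdan--Lusztig basis of $S_n$ has no categorification over $\k$.
\item There is a constant $c>1$ such that, for each large $n$, the conclusion of (2) holds for some prime $p>c^n$.
\end{enumerate}
\end{corollary}
\begin{proof}
Statement (1) follows from Theorems~\ref{thm:abe} and \ref{thm:finite}.

For each prime $p$ there is an $n_0$ such that the $p$-canonical and Kazhdan--Lusztig bases of $S_n$ differ for all $n\geq n_0$.
For $p=2$ this is Braden's example \cite{WB}.
For odd $p$ it follows from \cite{Wil}, where every Fibonacci number is shown to occur as an intersection form, because every prime divides a positive Fibonacci number.
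Choose $n_1\in\{n_0,n_0+1\}$ prime to $p$.
A categorification of the Kazhdan--Lusztig basis of $S_n$ with $n\geq n_1$ restricts to one for the parabolic subgroup $S_{n_1}$. This contradicts (1), and proves (2).

Statement (3) follows from (1) and the exponential growth of torsion primes, proved by Kontorovich, McNamara and Williamson in the appendix to \cite{Wil}.
\end{proof}

\section{Reconstruction from the Hom Formula}\label{sec:general}

Now $(W,S)$ and $\k$ are arbitrary, and $\cC$ is a categorification that satisfies the Hom formula.
By duality, each $\Hom^\bullet(B_{\ux},B_{\uy})$ is a free left $R$-module of finite rank, and $\End^\bullet(B_s)$ has graded rank $1+v^2$.
Proposition~\ref{prop:onecolor} therefore applies. It gives one-color morphisms, vectors $\alpha_s$ in $\fh^*=\End^2(\one)$, and functionals $\partial_s$.
We assume that $\alpha_s\neq0$ and $\partial_s\neq0$. This is automatic when the characteristic is not $2$, since $\partial_s(\alpha_s)=2$.

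\subsection{Localization}\label{ss:loc}

Let $\cC_Q$ be the idempotent completion of the additive category with morphism spaces $Q\otimes_R\Hom^\bullet(X,Y)$.
Since $f\,s(f)$ slides across $B_s$, a nonzero polynomial placed in any region becomes invertible. So $\cC_Q$ is monoidal.
It is Krull--Schmidt, and the functor $\cC\to\cC_Q$ is faithful.

The idempotent $\eta\epsilon/\alpha_s$ gives a decomposition $B_s\cong\one\oplus Q_s$, and $f^L=s(f)^R$ on $Q_s$ by \eqref{eq:forcing}.
Cancelling in $B_sB_s\cong B_s\oplus B_s$ shows that $Q_sQ_s\cong\one$.
Each product $Q_{\uw}=Q_{s_1}\cdots Q_{s_k}$ is therefore invertible, with endomorphism ring $Q$.
We have $B_{\uw}=\bigoplus_{\ue}Q^{\ue}$, where $Q^{\ue}$ is the product for the subword selected by $\ue$.
By \eqref{eq:deodhar} and induction on length, $\Hom(Q_{\uw},\one)=0$ unless $\uw$ expresses the identity.
Hence $\Hom(Q_{\ux},Q_{\uy})=0$ unless $\ux$ and $\uy$ express the same element.

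Let $I=\{s,t\}$ with $m=m_{st}<\infty$. Put $X=B_{{}_s\underline{m}}$ and $X'=B_{{}_t\underline{m}}$.
The difference $\ch X-\ch X'$ is a linear combination of shorter products of $b_s$ and $b_t$.
So $X\oplus Z\cong X'\oplus Z'$, where $Z$ and $Z'$ are sums of shifts of shorter products.
Let $\beta_{st}:X\to X'$ be the component of such an isomorphism.
On each side exactly one localized summand has type $w_I$, so $\beta_{st}$ induces an isomorphism $Q_{{}_s\underline{m}}\to Q_{{}_t\underline{m}}$.

It follows that the isomorphism class $Q_w$ of $Q_{\uw}$ depends only on the element $w$ that $\uw$ expresses.
Comparing the left and right actions of $R$ on $Q_w$ shows that the reflections $s$ generate an action of $W$.
Thus $\fh$ is a realization.

\begin{lemma}\label{lem:generation}
The morphisms between the $B_{\uw}$ are generated by polynomials, the one-color morphisms, and the $\beta_{st}$.
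\end{lemma}
\begin{proof}
For each subexpression $\ue$ of $\uw$ with $\uw^{\ue}=1$, build a light leaf $\LL_{\ue}:B_{\uw}\to\one$ of degree $d(\ue)$ from these morphisms, by the usual recipe \cite[\S2.6]{San}.
After $i$ steps it has mapped the first $i$ factors to $B_{\underline{r}}$, where $\underline{r}$ is a rex of the $i$-th element of the Bruhat stroll of $\ue$.
Only the $Q_x$ with $x$ below that element occur in $B_{\underline{r}}$.
So $\LL_{\ue}$ vanishes on $Q^{\uc}$ unless $\uc\leq\ue$ in the path dominance order.

On $Q^{\ue}$, each step is an isomorphism onto the summand $Q_{\underline{r}}$.
Indeed, rex moves are invertible on top summands, and $\epsilon$, $\mu$ and $\epsilon\mu$ are nonzero on $\one$, $Q_s\otimes\one$ and $Q_sQ_s$, respectively.
The $\LL_{\ue}$ are therefore linearly independent over $R$.
By \eqref{eq:deodhar} their span has the same graded rank as $\Hom^\bullet(B_{\uw},\one)$, so they form a basis.
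The general case follows by bending strands with $\nu\eta$ and $\epsilon\mu$.
\end{proof}

\subsection{Finite parabolic subgroups}

Let $J$ be finitary, and let $\uw$ be a rex of $w_J$.
Let $T_J$ be the indecomposable summand of $B_{\uw}$ whose localization contains $Q_{w_J}$.
It does not depend on $\uw$, up to isomorphism. Indeed, a rex move followed by a rex move back induces an endomorphism of $T_J$ that is nonzero on $Q_{w_J}$, so it is not nilpotent and must be invertible.

The rex may begin or end with any $s\in J$.
By Lemma~\ref{lem:absorption}, $T_JB_s\cong T_J(1)\oplus T_J(-1)\cong B_sT_J$, and the maps induced by $\epsilon$ are split surjective.
It follows that the localization of $T_J$ contains each $Q_x$ with $x\in W_J$ exactly once.
Hence $\Hom^\bullet(T_J,\one)$ is free of rank one. Fix a generator $\theta^J$, and let $d_J$ be its degree.

Put $\Gamma_J=\Hom^\bullet(T_J,-)$. By localization, $\Gamma_J$ is faithful on the $B_{\ux}$ with $\ux$ an expression in $J$.
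If $\ux$ has length $r$, then $\Gamma_J(B_{\ux})$ is free of graded rank $v^{d_J}(v+v^{-1})^r$, by duality.
Choose sections $\rho_s:T_J\to T_JB_s$ of $\id\otimes\epsilon$, of degree $-1$.
Define $\theta^J_{\varnothing}=\theta^J$ and $\theta^J_{\ux s}=(\theta^J_{\ux}\otimes\id)\rho_s$.
Then $\theta^J_{\ux}$ is the unique element of $\Gamma_J(B_{\ux})$ of the lowest degree $d_J-r$ that satisfies $\epsilon^{\otimes r}\theta^J_{\ux}=\theta^J$.

\begin{lemma}\label{lem:gamma}
Placing polynomials in the regions of $\theta^J_{\ux}$ defines an isomorphism $B^{\fh}_{\ux}(-d_J)\to\Gamma_J(B_{\ux})$.
Under these isomorphisms, each one-color morphism of $\cC$, tensored with identities, acts as the corresponding morphism of bimodules.
\end{lemma}
\begin{proof}
The map is well defined because invariant polynomials slide.
The graded ranks agree, so it suffices to prove surjectivity, which we do by induction on length.

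Let $\hat\rho=(\id\otimes\epsilon\mu)(\rho_s\otimes\id):T_JB_s\to T_J$, a map of degree $-1$.
It is split surjective because $\hat\rho(\id\otimes\eta)=\id$.
Thus $(\hat\rho,\ \id\otimes\epsilon)$ is an isomorphism $T_JB_s\to T_J(-1)\oplus T_J(1)$.
By duality, $\Gamma_J(B_{\ux}B_s)$ is spanned by the maps $(a\otimes\id)\rho_s$ and $(\id\otimes\eta)a$, for $a\in\Gamma_J(B_{\ux})$.
The former lie in the image by induction. So do the latter, since
\[(\id\otimes\eta)a=(\id\otimes\eta\epsilon)(a\otimes\id)\rho_s \qquad\text{and}\qquad \eta\epsilon=\delta_s^L-s(\delta_s)^R.\]

The characterization of $\theta^J_{\ux}$ shows that $\epsilon$ and $\nu$, applied in any position, preserve these elements.
The formula for $\eta$ then follows from $\eta\epsilon=\delta_s^L-s(\delta_s)^R$.
The formula for $\mu$ follows from $\mu(\id\otimes f\otimes\id)\nu=\partial_s(f)$.
\end{proof}

In particular, the summands $Q^{\ue}$ correspond on the two sides, and $\theta^J_{\ux}$ has a nonzero component in each of them.

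Return to $I=\{s,t\}$, and write $\theta_X$ and $\theta_{X'}$ for the elements attached to the two alternating expressions.
By degree, $\beta_{st}\theta^I_X$ is a multiple of $\theta^I_{X'}$. It is nonzero, as one sees on the top summand.
Rescale $\beta_{st}$ so that $\beta_{st}\theta^I_X=\theta^I_{X'}$.
Then $\beta^{\fh}_{st}=\Gamma_I(\beta_{st})$ is a morphism in Abe's sense that preserves the $1$-tensor. Thus $\fh$ is admissible.

\begin{lemma}\label{lem:braid}
Let $J\supset I$ be finitary, and let $\uy$ and $\uz$ be expressions in $J$.
Then $\Gamma_J$ sends $\id_{B_{\uy}}\otimes\beta_{st}\otimes\id_{B_{\uz}}$ to $\id\otimes\beta^{\fh}_{st}\otimes\id$.
\end{lemma}
\begin{proof}
Let $\iota:T_I\to X$ and $\pi:X\to T_I$ be the inclusion and projection.
The idempotent $\iota\pi$ preserves the lines spanned by $\theta_X^I$ and $\theta^J_X$.
It fixes both vectors, because their top components are nonzero.

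The endomorphism $\pi\theta^I_X$ of $T_I$ is not nilpotent.
Its degree is at most $0$, since $\iota\in\Gamma_I(X)$ has degree $0$.
As $\End^\bullet(T_I)$ is bounded below, $\pi\theta^I_X$ is an automorphism of degree $0$.
So $\theta^J_X=\theta^I_X\gamma$ for some $\gamma:T_J\to T_I$.
Applying $\epsilon^{\otimes m}$ gives $\theta^J=\theta^I\gamma$.

Let $\rho:T_J\to B_{\uy}T_JB_{\uz}$ be a homogeneous section of the map that applies $\epsilon$ to each outer strand.
For $Y\in\{X,X'\}$, the map $(\id\otimes\theta^I_Y\gamma\otimes\id)\rho$ has the degree and normalization that characterize the lowest element of $\Gamma_J(B_{\uy}YB_{\uz})$.
For $f\in B^{\fh}_{{}_s\underline{m}}$, we have $\beta_{st}\circ f\theta^I_X=\beta^{\fh}_{st}(f)\theta^I_{X'}$ by definition.
Precompose this identity with $\gamma$, tensor it with identities, and precompose with $\rho$.
Placing polynomials in the outer regions then gives the claim.
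\end{proof}

\subsection{Gluing}

\begin{theorem}\label{thm:general}
Let $\cC$ be a categorification of $H$ over a field $\k$ that satisfies the Hom formula.
In characteristic $2$, assume that all $\alpha_s$ and $\partial_s$ are nonzero.
Then there are an admissible realization $\fh$, unique up to isomorphism and rescaling, and a graded monoidal equivalence $\cC\simeq\sH(\fh)$ that sends $B_s$ to $B_s^{\fh}$.
\end{theorem}
\begin{proof}
Let $\cF$ be the free graded monoidal category on the objects $s\in S$, the polynomials, the one-color morphisms, and the $\beta_{st}$.
There are monoidal functors $\Psi:\cF\to\cC$ and $\Psi':\cF\to\sH(\fh)$.
They are full by Lemma~\ref{lem:generation} and Theorem~\ref{thm:abe}. It suffices to show that they have the same kernel.

For finitary $J$, let $\cF_J$ be the subcategory generated by the colors in $J$.
Lemmas~\ref{lem:gamma} and \ref{lem:braid} give $\Gamma_J\Psi\cong\Psi'$ on $\cF_J$, up to shift.
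Since $\Gamma_J$ is faithful, $\Psi$ and $\Psi'$ have the same kernel on $\cF_J$.
Let $\cG$ be the quotient of $\cF$ by the monoidal ideal generated by these kernels, for all finitary $J$.
Both functors factor through $\cG$.

The one-color relations hold in $\cG$, so we can form $\cG_Q$ and the objects $Q_{\uw}$ as in \S\ref{ss:loc}.
For each finitary $J$, the localized Hecke category of $W_J$ maps to $\cG_Q$, compatibly with inclusions of subsets.
In that category the $Q_{\uw}$ are twisted bimodules, and every morphism between two of them is a $Q$-multiple of a composite of the canonical isomorphisms
\[Q_sQ_s\cong\one,\qquad Q_{{}_s\underline{m}}\cong Q_{{}_t\underline{m}}.\]
Any two such composites with the same source and target agree there.
By Theorem~\ref{thm:coherence}, any two composites of these isomorphisms with the same source and target agree in $\cG_Q$, whichever colors they involve.

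Each generator of $\cF$ lies in some $\cF_J$. So each of its localized components is a $Q$-multiple of such a composite.
It follows that $\Hom_{\cG_Q}(Q_{\ux},Q_{\uy})$ is spanned by a single isomorphism if $\ux$ and $\uy$ express the same element, and is zero otherwise.
The functors from $\cG_Q$ to the localizations of $\cC$ and $\sH(\fh)$ are therefore faithful.
Localization is faithful on $\cC$ and on $\sH(\fh)$.
Hence the kernels of $\Psi$ and $\Psi'$ both equal the kernel of $\cF\to\cG_Q$.

For uniqueness, note that $\fh^*=\End^2(\one)$.
By Proposition~\ref{prop:onecolor}, the pair $(\alpha_s,\partial_s)$ is determined by $B_s$ up to rescaling.
\end{proof}

Our proof of Theorem~\ref{thm:finite} depends on the longest element, while Theorem~\ref{thm:general} assumes the Hom formula.
We do not know whether both hypotheses can be dropped at once.

\begin{question}
Let $W$ be an affine Weyl group. Does every categorification of a basis of Kazhdan--Lusztig type have the same indecomposable characters as the Hecke category of some realization?
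Here the condition at the longest element should be imposed in every finite standard parabolic subgroup.
\end{question}

\begin{thebibliography}{EW17}

\bibitem[Ab1]{Abe19} N.~Abe, \emph{A bimodule description of the Hecke category}, Compos. Math. \textbf{157} (2021).

\bibitem[Ab2]{Abe21} N.~Abe, \emph{A homomorphism between Bott--Samelson bimodules}, Nagoya Math. J. \textbf{256} (2024).

\bibitem[AR]{AR} P.~Achar and S.~Riche, \emph{Modular perverse sheaves on flag varieties I: tilting and parity sheaves}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

\bibitem[CL]{CL} S.~Cautis and A.~Lauda, \emph{Implicit structure in 2-representations of quantum groups}, Selecta Math. \textbf{21} (2015).

\bibitem[Eli]{Eli} B.~Elias, \emph{The two-color Soergel calculus}, Compos. Math. \textbf{152} (2016).

\bibitem[EW14]{EW14} B.~Elias and G.~Williamson, \emph{The Hodge theory of Soergel bimodules}, Ann. of Math. \textbf{180} (2014).

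\bibitem[EW16]{EW} B.~Elias and G.~Williamson, \emph{Soergel calculus}, Represent. Theory \textbf{20} (2016).

\bibitem[EW17]{EW17} B.~Elias and G.~Williamson, \emph{Diagrammatics for Coxeter groups and their braid groups}, Quantum Topol. \textbf{8} (2017).

\bibitem[JW]{JW} L.~T.~Jensen and G.~Williamson, \emph{The $p$-canonical basis for Hecke algebras}, Contemp. Math. \textbf{683} (2017).

\bibitem[JMW]{JMW} D.~Juteau, C.~Mautner and G.~Williamson, \emph{Parity sheaves}, J. Amer. Math. Soc. \textbf{27} (2014).

\bibitem[KW]{KW} D.~Kazhdan and H.~Wenzl, \emph{Reconstructing monoidal categories}, Adv. Soviet Math. \textbf{16} (1993).

\bibitem[Lib]{Lib} N.~Libedinsky, \emph{Sur la cat\'egorie des bimodules de Soergel}, J. Algebra \textbf{320} (2008).

\bibitem[MM]{MM} V.~Mazorchuk and V.~Miemietz, \emph{Cell 2-representations of finitary 2-categories}, Compos. Math. \textbf{147} (2011).

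\bibitem[Nec]{Nec} L.~Nechitailo, \emph{Explicit $H_3$ relation in the diagrammatic Hecke category}, arXiv:2609.34053.

\bibitem[Ric]{Ric} S.~Riche, \emph{La th\'eorie de Hodge des bimodules de Soergel}, S\'eminaire Bourbaki, Ast\'erisque \textbf{414} (2019).

\bibitem[RW]{RW} S.~Riche and G.~Williamson, \emph{Tilting modules and the $p$-canonical basis}, Ast\'erisque \textbf{397} (2018).

\bibitem[San]{San} C.~Sandvik, \emph{Calculating double-leaf coefficients in the Hecke category}, arXiv:2610.05299.

\bibitem[So90]{So90} W.~Soergel, \emph{Kategorie $\mathcal O$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem[So00]{So00} W.~Soergel, \emph{On the relation between intersection cohomology and representation theory in positive characteristic}, J. Pure Appl. Algebra \textbf{152} (2000).

\bibitem[So07]{So07} W.~Soergel, \emph{Kazhdan--Lusztig-Polynome und unzerlegbare Bimoduln \"uber Polynomringen}, J. Inst. Math. Jussieu \textbf{6} (2007).

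\bibitem[WB]{WB} G.~Williamson, \emph{Modular intersection cohomology complexes on flag varieties}, with an appendix by T.~Braden, Math. Z. \textbf{272} (2012).

\bibitem[Wil]{Wil} G.~Williamson, \emph{Schubert calculus and torsion explosion}, with a joint appendix with A.~Kontorovich and P.~J.~McNamara, J. Amer. Math. Soc. \textbf{30} (2017).

\end{thebibliography}

\end{document}
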